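# The log canonical threshold and rationality are not topological invariants of isolated hypersurface singularities

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Two hypersurface germs in $(\mathbb C^n,0)$ are *topologically equivalent* if a germ of homeomorphism of $(\mathbb C^n,0)$ carries one onto the other. Zariski asked whether such germs have the same multiplicity. Budur [Bu, §1.6] asked whether they can have different log canonical thresholds.

**Previous results.** For plane curves, both invariants are topological. For normal surfaces, rationality is topological, by theorems of Artin and Neumann. In families with constant Milnor number, the threshold is constant (Varchenko [Va]), and so is the multiplicity (Fernández de Bobadilla–Pełka [FP]). McLean [Mc] proved that the embedded *contact* type of the link determines both.

In 2026 OpenAI announced counterexamples to Zariski's conjecture, with multiplicities $(4,5)$ in $\mathbb C^4$ and $(2,3)$ in very high dimension. I rely on the account in [Sa], which reports no result on thresholds or rationality. I know of no earlier answer to Budur's question, and of no examples with unbounded ratio of multiplicities. The announced examples are not used below.

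Write $\tilde\alpha(f)$ for the minimal exponent of $f$, that is, its least spectral number.

**Theorem.** *Let $M\ge3$. In every sufficiently large dimension there are topologically equivalent polynomial germs $g,f_2,\dots,f_M$ with isolated singularities such that*
$$\operatorname{lct}(g)<1/M,\qquad \operatorname{mult}(g)>M,\qquad \tilde\alpha(f_m)>M,\qquad \operatorname{mult}(f_m)=m .$$
*In particular, each $f_m$ defines a rational singularity and has threshold $1$, while $g$ is not log canonical.*

This answers Budur's question. It also shows that rationality, log canonicity and the geometric genus are not embedded topological invariants, and that any two multiplicities $\ge2$ occur in a common topological type.

**Corollary.** *For every $M\ge3$ there is a topological type of isolated hypersurface singularities whose set of multiplicities is exactly $\{2,\dots,M\}$.*

The dimensions are enormous. Nothing is claimed about surfaces or about bi-Lipschitz equivalence.

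**Method.** We use the Sebastiani–Thom isomorphism, which by Massey's theorem [Ma] holds for *sheaves* of vanishing cycles, along critical loci of any dimension. We build functions $F$ that have the form $U(\xi)+z\tau^2$ along each of their singular curves. The vanishing cycles there are the Milnor lattice of $U$ tensored with the sign local system, which is acyclic once $2$ is inverted. Each curve therefore contributes an orthogonal summand to the real Seifert form of $F+z^N$. So we can add Seifert forms, as well as multiply them, while keeping the threshold small. We use this to correct a single cyclotomic integer, which is the only obstruction left by an arithmetic argument.

The decomposition in §4 follows Yomdin, Lê and Siersma [Si], and formula (2) is a variant of the Steenbrink–Saito formula [S2]. The use of Chebyshev polynomials is Chmutov's. Products of cotangents appear as Seifert invariants in [BS]. I believe the announced $(2,3)$ example also uses Seifert forms of Thom–Sebastiani sums, and I claim no novelty for that general strategy.

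## 2. Standard facts

A *singularity* is a germ $f$ with an isolated critical point, in some number $n$ of variables. It has a Milnor lattice $H(f)$, a monodromy $h$, and a unimodular Seifert form $L$ with $L(hx,y)=(-1)^nL(y,x)$. We write $f\oplus g$ for the sum in separate variables. We write $f\approx g$ if $f$ and $g$ have equally many variables and isomorphic integral Seifert forms. Weighted homogeneous polynomials have degree $1$ and weights in $(0,1)$.

**(F1)** With the usual sign normalization, $(H,h,L)$ is multiplicative under $\oplus$, and spectral numbers add [AGV]. So $\approx$ is compatible with $\oplus$, and $\tilde\alpha$ is additive.

**(F2)** If $n\ge4$ and $f\approx g$, the links are isotopic, so the germs are topologically equivalent [Du, Ka].

If $h$ has odd order, let $h^{1/2}$ be its square root in $\langle h\rangle$, and put $b(x,y)=L(h^{1/2}x,y)$. This form is unimodular, $h$-invariant, $(-1)^n$-symmetric and multiplicative. Together with $h$ it determines $L$.

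**(F3)** Let $n$ be even and let $h$ have odd order. Each eigenspace of $h$ has an orthogonal basis for $b(x,\bar y)$ indexed by the spectral numbers $\alpha$ belonging to that eigenvalue. The sign of a basis vector depends only on $n$ and $\alpha$, and it changes under $\alpha\mapsto\alpha+1$. This is the semisimple case of Némethi's theorem [Ne]; see also [BH].

Summing over the spectrum, put
$$\sigma(f)=\sum_\alpha e^{\pi i\alpha},\qquad s(f)=i^{-n}\sigma(f).$$
Both are multiplicative. The number $s(f)$ is real and is unchanged by adding squares. In the situation of (F3) it is a linear combination of eigenspace signatures, so it is additive under orthogonal sums of real Seifert forms.

**(F4)** The weights $w_j$ of a weighted homogeneous singularity determine it up to $\approx$. Its spectrum is $\prod(t^{w_j}-t)/(1-t^{w_j})$ [St]. Thus
$$\mu=\prod(1/w_j-1),\qquad \tilde\alpha=\sum w_j,\qquad \sigma=\prod\frac{1+e^{\pi iw_j}}{1-e^{\pi iw_j}},\qquad s=\prod\cot\frac{\pi w_j}2 .$$

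**(F5)** One has $\operatorname{lct}=\min(1,\tilde\alpha)$, and rationality is equivalent to $\tilde\alpha>1$. If every monomial of $f$ has weight at least $1$ for positive weights $w_j$, then $\operatorname{lct}(f)\le\sum w_j$ [Ko, S1].

**(F6)** Let $J(f)$ be the Jacobian ideal. If $g-f\in\mathfrak mJ(f)^2$, then $f$ and $g$ are right equivalent [To]. If both are invariant under a finite linear group, the equivalence can be taken equivariant, by averaging the vector field in the homotopy proof.

**(F7)** The Lefschetz numbers $1+(-1)^{n-1}\operatorname{tr}h^k$ are topological invariants, and they vanish for $0<k<\operatorname{mult}f$ [AC].

**Notation.** Fix a prime $p\ge5$. Let $u\equiv3\pmod4$ be large, and put
$$d=p^u,\qquad N=pd,\qquad \Gamma=\mathbb Z/N .$$
Asymptotic notation refers to $u\to\infty$, with constants depending only on $p$. Set
$$K=x^{p^2+1}y+y^N,\qquad Z=\bigoplus_{k=1}^{u+1}\big(x^{p^k}+y^{p^k}\big).$$
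The weights of $K$ are $v/N$ and $1/N$, where $v=(N-1)/(p^2+1)$ is an integer. The exact power of $p$ dividing $v+1$ is $p^2$.

## 3. A criterion for isomorphism of Seifert forms

Call $f$ *admissible* if it has an even number of variables, $h^N=1$, and $H(f)$ is stably permutation. The last condition means that $H(f)\oplus P\cong P'$ for permutation $\mathbb Z\Gamma$-lattices $P,P'$. Admissibility is preserved by $\oplus$.

**Lemma 1.** *Let $f$ be a weighted homogeneous singularity in an even number of variables, all of whose weights have the same reduced denominator $q\mid N$. Then $f$ is admissible, with characteristic polynomial $(t-1)(t^q-1)^{(\mu-1)/q}$.*

*Proof.* The monodromy generates a free action of $\mathbb Z/q$ on $f^{-1}(1)$. The quotient is smooth and affine, so it is homotopy equivalent to a finite complex of dimension $n-1$. This gives an exact sequence
$$0\to H(f)\to C_{n-1}\to\dots\to C_0\to\mathbb Z\to0$$
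with each $C_j$ free over $\mathbb Z[\mathbb Z/q]$. Compare it with the $2$-periodic resolution of $\mathbb Z$. Schanuel's lemma gives $H(f)\oplus\text{free}\cong\mathbb Z\oplus\text{free}$. ∎

**Lemma 2.** *Let $H$ be a permutation $\mathbb Z\Gamma$-lattice with a free orbit. Let $b,b'$ be even, unimodular, invariant symmetric forms on $H$ that are equivariantly isometric over $\mathbb R$. Suppose some eigenspace is indefinite. Then $b^{\otimes4}$ and $b'^{\otimes4}$ are equivariantly isometric over $\mathbb Z$.*

*Proof.* All isometries below are equivariant. The transitive permutation $\mathbb Z_p\Gamma$-lattices are pairwise non-isomorphic, and their endomorphism rings are local with residue field $\mathbb F_p$. So the endomorphism ring $R$ of any permutation $\mathbb Z_p\Gamma$-lattice satisfies $R/\operatorname{rad}R=\prod M_{m_j}(\mathbb F_p)$, where the $m_j$ count the orbits of each size.

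*Step 1: the tensor squares are isometric over $\mathbb Q$ and over every $\mathbb Z_\ell$.* Write $b'=b(a\,\cdot,\cdot)$, and let $\iota$ be the flip of $H\otimes H$. Then
$$a\otimes a=(a\otimes1)\,\iota\,(a\otimes1)\,\iota^{-1}.\tag{1}$$
Let $R$ be the endomorphism ring of $H\otimes H\otimes\mathbb Z_p$, with adjoint involution $*$. By (1), the self-adjoint unit $a\otimes a$ has square determinant in every factor of $R/\operatorname{rad}R$. By the classification of forms over $\mathbb F_p$, it equals $w^*w$ modulo the radical, for some $w$. Self-adjoint elements of $1+\operatorname{rad}R$ have self-adjoint square roots, given by the binomial series. Hence the squares are isometric over $\mathbb Z_p$.

For a prime $\ell\ne p$, the $\mathbb Z_\ell$-lattices split into cyclotomic components. The nontrivial components are unimodular hermitian lattices over étale quadratic extensions, so they have orthonormal bases.

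The invariant components are even and unimodular over $\mathbb Z_\ell$. They are therefore classified by rank and determinant, also when $\ell=2$. The two invariant sublattices over $\mathbb Z$ have determinants of the form $\pm p^j$. These agree modulo squares, because of the isometries over $\mathbb R$ and $\mathbb Z_p$. This gives isometries at all primes. The Hasse principle for quadratic and hermitian forms gives one over $\mathbb Q$.

*Step 2.* Replace $H,b,b'$ by their tensor squares. It remains to prove $b\otimes b\cong b'\otimes b'$.

Let $\mathbf U$ be the isometry group of $b$. It is the product of the orthogonal group of $H^\Gamma_{\mathbb Q}$ and of unitary groups for the fields $\mathbb Q(\zeta_{p^j})$, $j\ge1$. Let $\det$ denote the tuple of determinants over these fields. Let $\mathbf U'\subset\mathbf U(\mathbb A_f)$ be the image of the finite adelic points of the corresponding product of spin and special unitary groups. It contains all commutators. It also contains every element with $\det=1$ whose orthogonal component is a product of squares.

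Choose isometries $\gamma$ over $\mathbb Q$ and $k$ over $\hat{\mathbb Z}$ from $b'$ to $b$. Then $g=\gamma k^{-1}$ lies in $\mathbf U(\mathbb A_f)$, and $(H,b')\cong(gH,b)$. Since $\det g\cdot\overline{\det g}=1$,
$$\det g^2=\frac{\det\gamma}{\overline{\det\gamma}}\cdot\frac{\overline{\det k}}{\det k}.$$
Using orthogonal bases, choose $\gamma_1\in\mathbf U(\mathbb Q)$ with determinant $\det\gamma/\overline{\det\gamma}$ and trivial orthogonal component.

There is also an isometry $\kappa$ of $H\otimes\hat{\mathbb Z}$ with determinant $\det k/\overline{\det k}$ whose orthogonal component is a square. At $\ell\ne p$, use the orthonormal bases. At $p$, write $k=k_0k_1$ with $k_0\in\prod GL_{m_j}(\mathbb Z_p)$ and $k_1\equiv1$ modulo the radical. Conjugation fixes $\det k_0$, so we may take
$$\kappa_p=\big(k_1(k_1^*k_1)^{-1/2}\big)^2 .$$
Thus $\gamma_1^{-1}g^2\kappa\in\mathbf U'$.

Let $\mathbf U_2,\mathbf U_2'$ be the corresponding groups for $H\otimes H$. The map $x\mapsto x\otimes1$ lifts to the simply connected groups, so it sends $\mathbf U'$ into $\mathbf U_2'$. Applying (1) to $g$, we get
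$$g\otimes g\in(\gamma_1\otimes1)\,\mathbf U_2'\,(\kappa^{-1}\otimes1).$$
The original lattice has an indefinite eigenspace and contains every character. Hence every eigenspace of its fourth power is indefinite, of dimension at least $8$. By strong approximation [PR, Theorem 7.12], each element of $\mathbf U_2'$ is a rational isometry times one that stabilizes $H\otimes H$. So $(g\otimes g)(H\otimes H)$ is isometric to $H\otimes H$. ∎

**Proposition 3.** *Let $f,f'$ be admissible, with equally many variables, the same characteristic polynomial, and $s(f)=s(f')$. Then $(f\oplus Z)^{\oplus4}\approx(f'\oplus Z)^{\oplus4}$.*

*Proof.* We check the hypotheses of Lemma 2.

*Modules.* Suppose $H(f)\oplus P\cong P'$. Krull–Schmidt over $\mathbb Z_p$ gives $P'=P\oplus P_f$, where the permutation lattice $P_f$ is determined by the characteristic polynomial. By (F7), $\operatorname{tr}h=1$, so $P_f$ has a one-point orbit. By Lemma 1, $P_{f\oplus Z}=P_f\otimes P_Z$ then has orbits of every size.

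Jacobinski's cancellation theorem [CR, §51] says, for an abelian group, that $E\oplus P\cong E'\oplus P$ implies $E\cong E'$ whenever $P$ is locally a summand of some $E^k$. Hence
$$H(f\oplus Z)\cong P_{f\oplus Z}=P_{f'\oplus Z}\cong H(f'\oplus Z).$$

*Real forms.* The spectra of $f\oplus Z$ and $f'\oplus Z$ lie in $\frac1N\mathbb Z$. Compare their sums $\sum e^{\pi i\ell\alpha}$ for $\ell\in\mathbb Z$.

- For even $\ell$, these are traces of powers of $h$, so they agree.
- For odd $\ell$ prime to $p$, they are Galois conjugates of $\sigma$, so they agree.
- For odd multiples $\ell$ of $p$, both vanish, because the summand $x^p$ contributes the factor $\sum_{j=1}^{p-1}(-1)^j=0$.

So the spectra agree modulo $2$, and (F3) gives a real isometry.

*Parity and indefiniteness.* Splitting off $x^p$ writes each form as a tensor product of two alternating forms, so it is even. Both $2/p$ and $1+2/p$ are spectral numbers of $x^p+y^p$, so (F3) gives an indefinite eigenspace. ∎

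## 4. Adding summands along singular curves

Let $F(x,z)$ be weighted homogeneous in an even number $n\ge4$ of variables. Suppose $z$ has weight $1/d$ and $x_j$ has weight $w_j\in\frac1N\mathbb Z$. Then $P(x)=F(x,1)$ is invariant under $\gamma=\operatorname{diag}(e^{2\pi idw_j})$. Call $F$ a *host* if the following hold.

- **(H1)** $F(x,0)$ has an isolated singularity.
- **(H2)** Every singular point $\nu$ of $P^{-1}(0)$ is fixed by $\gamma$ and has local coordinates $(\xi,\tau)$ in which $P=U_\nu(\xi)+\tau^2$. Here $U_\nu$ is weighted homogeneous with weights $w_j'\in\frac1N\mathbb Z$, and $\gamma$ fixes $\tau$ and multiplies $\xi_j$ by $e^{2\pi idw_j'}$.

By (H1), $P$ has finitely many critical points. For $e\in\{d,N\}$ and a large constant $\lambda$, put
$$F_e=\lambda F+z^e,\qquad M_e=\bigoplus_\nu\mathbb Z[\mathbb Z/e]\otimes H(U_\nu),\qquad \Theta=\frac1{\sin(\pi/2N)}-\frac1{\sin(\pi/2d)} .$$

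**Proposition 4.** *Both $F_e$ have isolated singularities and satisfy $h^N=1$. There is an isomorphism of $\mathbb Z\Gamma$-modules $H(F_N)\oplus M_d\cong H(F_d)\oplus M_N$, and*
$$s(F_N)=s(F_d)+\Theta\sum_\nu s(U_\nu).\tag{2}$$

*Proof. A Milnor neighbourhood.* For $z\ne0$, substitute $x_j=z^{dw_j}y_j$, so that $F=z^dP(y)$. The critical values of $F_e(\cdot,z)$ are $cz^d+z^e$, where $c$ runs over the critical values of $\lambda P$. Fix small Milnor balls in the coordinates of (H2). Take $\lambda$ so large that every nonzero $c$ has $|c|>4^N$, and that these balls serve for all values $|\lambda P|\le4^N$.

Let $B=\{\sum|R^{-w_j}x_j|^2\le1\}$ with $R\gg\lambda$. By (H1), the function $\lambda F(\cdot,z)+\epsilon z^e$ is a submersion on $\partial B$ wherever its modulus is at most $1$, for all $|z|\le2$ and $\epsilon\in[0,1]$. Put
$$Y=\{x\in B,\ |z|\le2,\ |F_e|\le1\},\qquad X_t=Y\cap F_e^{-1}(t).$$
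By the list of critical values, the origin is the only critical point in $Y$, and $F_e$ is a submersion along $|z|=2$. Also, $z:X_0\to\{|z|\le2\}$ is a fibration away from $0$, and its central fibre is a cone. So $X_0$ and $Y$ are contractible, and the fibres $X_t$ with $|t|=1$ carry the Milnor lattice and monodromy.

The Seifert form is computed, up to a universal sign, as follows. Given two cycles in $X_1$, move one to $X_{-1}$ along a half-circle, and intersect chains in $Y$ bounded by the two cycles.

*The inner part.* Let $Y^-$ and $X^-_t$ be the parts where $|z|\le1/2$. Deform $F_e$ to $\lambda F$ through $\lambda F+\epsilon z^e$. Over $|t|=1$ the inner fibres remain smooth and transverse to the boundary. So $Y^-$, together with the bundle $(X_t^-)_{|t|=1}$, is independent of $e$. By weighted homogeneity, $Y^-$ is contractible and this bundle has monodromy of order dividing $N$.

*The tubes.* Let $Y_\nu\subset Y$ be the part where $1/2\le|z|\le2$ and $y$ lies in the ball at $\nu$. By (H2), the functions $\xi_j'=z^{dw_j'}\xi_j$ and $\tau'=z^{(d-1)/2}\tau$ are single-valued there. In these coordinates,
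$$F_e=\lambda\big(U_\nu(\xi')+z\tau'^2\big)+z^e.\tag{3}$$
Fix $|t|=1$ and drop it from the notation. Put $T_\nu=X\cap Y_\nu$ and $S_\nu=T_\nu\cap X^-$. Outside the $T_\nu$, the map $z$ is a fibration over the annulus $1/2\le|z|\le2$. So $X$ deformation retracts onto $X^-\cup\bigcup T_\nu$.

The general fibre of $z$ on $T_\nu$ is a Milnor fibre of $U_\nu+\tau^2$. The $e$ fibres over $z^e=t$ are contractible. Hence $H_*(T_\nu,S_\nu)$ consists of $e$ copies of $H(U_\nu)$, in degree $n-1$. The function (3) is homogeneous for the weights $\big(w',\frac{e-1}{2e},\frac1e\big)$, and the associated circle action preserves $Y_\nu$. So $h$ permutes the copies cyclically. Since $e$ is odd, $h^e$ acts on each copy as $h_{U_\nu}^e$. Therefore $H_*(X,X^-)$ is $M_e$, placed in degree $n-1$.

Over $|z|=1/2$, the function $t-z^e$ has winding number zero. By Sebastiani–Thom for (3), the reduced homology of the fibres of $S_\nu$ over this circle is $H(U_\nu)$ tensored with the sign local system of $z\tau'^2$. By the Wang sequence, $H_j(S_\nu;\mathbb Z[\frac12])=0$ for $j\ge2$. So with coefficients in $\mathbb Z[\frac12]$ we have, equivariantly,
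$$H_{n-1}(X)=H_{n-1}(X^-)\oplus\bigoplus_\nu H_{n-1}(T_\nu),\qquad H_{n-1}(T_\nu)=H_{n-1}(T_\nu,S_\nu).\tag{4}$$
In particular $h^N=1$.

*Integral modules.* There is an exact sequence
$$0\to H^-\to H(F_e)\to M_e\to C\to0,$$
where $H^-=H_{n-1}(X^-)$ and $C=H_{n-2}(X^-)$ do not depend on $e$. By (4), $C$ is a finite $2$-group. Let $M_e^0=\ker(M_e\to C)$.

The group $\operatorname{Ext}^1$ between $\mathbb Z\Gamma$-lattices is killed by the odd number $N$. So an extension of lattices splits if it does so after inverting $2$. This gives $H(F_e)\cong H^-\oplus M_e^0$. Applied to the fibre product $M_d\times_CM_N$, it gives $M_N^0\oplus M_d\cong M_d^0\oplus M_N$. The module statement follows.

*Seifert forms.* The weighted contraction retracts $Y_\nu$ onto its part over $|z|=1/2$, which fibres over the circle with contractible fibres. So $(n-1)$-cycles of $T_\nu$ bound in $Y_\nu$. Those of $X^-$ bound in $Y^-$, and can be pushed, with their chains, into $|z|<1/2$. Thus (4) is orthogonal for $L$ on both sides. The form on the first summand is independent of $e$. The form on $H_{n-1}(T_\nu)$ depends only on the model (3).

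Apply the same decomposition to the host $U_\nu(\xi)+\tau^2z^{d-2}+\tau^d$, which has exactly one tube, with the same model. Additivity of $s$ gives
$$s(F_N)-s(F_d)=\sum_\nu s(U_\nu)\big(s(D_N)-s(D_d)\big),\qquad D_e=\lambda(\tau^2z^{d-2}+\tau^d)+z^e .$$
Both curves $D_e$ are Newton nondegenerate and have $d$ branches, so the spectral number $1$ occurs $d-1$ times in each. Their spectral numbers below $1$ are the Newton degrees of the positive lattice points under the polygon [St]. Only the points $(1,j)$ with $j\ge(d-1)/2$ contribute differently. By symmetry, the spectrum of $D_e$ consists of a common part and the numbers
$$\tfrac12+\tfrac{2l+1}{2e},\qquad 0\le l<e .$$
These contribute $1/\sin(\pi/2e)$ to $s(D_e)$, which proves (2). ∎

## 5. Hosts with prescribed singular curves

From now on, $n=2\lceil d^{2/3}\rceil$. A *type* is a singularity $U=V\oplus K^{\oplus j}$ with $0\le j<p$. Here $V$ is weighted homogeneous with weights in $\frac1d\mathbb Z$, and its number of variables is even and $O(u\sqrt d)$.

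**Proposition 5.** *Suppose given $d^{O(1)}$ types $U$ and integers $0\le n_U\le(0.7d)^n$. For large $u$ there is a host with the weights of $(x^d)^{\oplus(n-2p+2)}\oplus K^{\oplus(p-1)}$ whose list $(U_\nu)$ consists of $n_U$ copies of each $U$, up to adding nondegenerate quadratic forms.*

*Proof.* We first construct a polynomial $Q$ with $2^\rho$ prescribed critical points, where $\rho=O(u)$. We then replicate these points.

*Step 1: prescribed critical points.* Assign to each vertex $c\in\{0,1\}^\rho$ a type $V_c\oplus K^{\oplus j_c}$ and a number $\beta_c$. Fix a finite set $E\subset\mathbb C$.

Add squares so that all $V_c$ use the same variables $t_{1,0},\dots,t_{m,0}$, with $m=O(u\sqrt d)$. The Milnor algebra of $V_c$ vanishes in weights above $m$. Hence there is $\ell=O(u)$ with $t_{a,0}^{2^{\ell+1}}\in J(V_c)$ for all $a$ and $c$.

Introduce further variables $t_{a,l}$ for $1\le l\le\ell$, and $\theta_1,\dots,\theta_\rho$. There are now $m'=O(u^2\sqrt d)$ variables, and we give each the weight $1/d$. Let $q$ run over the quadrics
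$$t_{a,l}^2-t_{a,l+1}\ \ (l<\ell),\qquad t_{a,\ell}^2,\qquad \theta_b^2-\theta_b .$$
Their common zeros are the points $(0,c)$. The germ of
$$Q_c=\beta_c+V_c+\sum_{a,\;l<\ell}(t_{a,l}^2-t_{a,l+1})^2+\sum_b(\theta_b-c_b)^2$$
at $(0,c)$ is $\beta_c+V_c$ plus squares of coordinates. Its Jacobian ideal contains every $q$.

The quotient of $\mathbb C[t,\theta]$ by the cubes $q^3$ is the product of its localizations at the points $(0,c)$. It is spanned by monomials with all exponents at most $5$. So there are polynomials $Q_*$ and $\chi_c$ of degree at most $5m'=o(d)$ such that, near each $(0,c')$ and modulo the cubes,
$$Q_*\equiv Q_{c'},\qquad \chi_c\equiv\delta_{cc'} .$$
Add $p-1$ pairs $(x_k,y_k)$ with the weights of $K$, and put
$$Q=Q_*+\sum_q g_q\,q^3+\sum_{k=1}^{p-1}\Big(K(x_k,y_k)+\sum_{c:\,j_c<k}\chi_c\,\big(x_ky_k+a_{ck}x_k^p+b_{ck}y_k^p\big)\Big).$$
Here the polynomials $g_q(t,\theta)$, of degree at most $d-6$, and the constants $a_{ck},b_{ck}$ are generic. The polynomial $Q$ has three properties.

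(a) Its monomials have weights in $\frac1d\mathbb Z\cap[0,1]$, and its part of weight $1$ has an isolated singularity. Indeed, the latter condition is open, and suitable $g_q$ give a Fermat polynomial plus $K^{\oplus(p-1)}$.

(b) At the point $(t,\theta,x,y)=(0,c,0,0)$, it is $\gamma$-equivariantly right equivalent to
$$Q_c+\sum_{k\le j_c}K(x_k,y_k)+\sum_{k>j_c}x_ky_k .$$
The difference lies in the cube of the Jacobian ideal of this model, so (F6) applies.

(c) It has no other critical point with value in $E$. By Sard's theorem, such a point lies in the base locus of the family. There $(t,\theta)=(0,c)$ for some $c$, and $x_k=y_k=0$ for $k>j_c$. For $k\le j_c$, the derivatives in $x_k,y_k$ at such a point are those of $K$. They vanish only if $x_k=y_k=0$.

*Step 2: replication.* Put $n'=n-1-m'-2(p-1)$. The Chebyshev polynomial of degree $d$ has $d-1$ nondegenerate critical points, half with value $1$ and half with value $-1$. Its critical values can be perturbed independently, since the differential of the critical value map is evaluation at $d-1$ distinct points.

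Choose perturbations $T_1,\dots,T_{n'}$ such that $T_k$ has each of the critical values $\pm1$ exactly $(d-3)/2$ times, and two further critical values $\eta_k,\eta_k'$. Arrange that $1$ and all the $\eta_k,\eta_k'$ are linearly independent over $\mathbb Q$. Then $\Sigma=T_1\oplus\dots\oplus T_{n'}$ is a Morse function. For $0\le k\le n'/2$, it has exactly
$$\Omega_k=\binom{2k}k\Big(\frac{d-3}2\Big)^{2k}$$
critical points with value $\eta_{2k+1}+\dots+\eta_{n'}$.

We have $\Omega_0=1$ and $\Omega_{k+1}\le d^2\Omega_k$. The largest $\Omega_k$ is at least $(d-3)^{n'-1}/(n'+1)$. This exceeds $(0.7d)^n$, because $(n-n')\log d=o(n)$. By the greedy algorithm, each $n_U$ is a sum of at most $nd^2$ numbers $\Omega_k$.

Choose $\rho=O(u)$ at the outset so that $2^\rho$ exceeds $nd^2$ times the number of types. For each term $\Omega_k$ of each $n_U$, use one vertex $c$, with type $U$ and $\beta_c=-(\eta_{2k+1}+\dots+\eta_{n'})$. Let $E$ consist of the negatives of the critical values of $\Sigma$. Give the unused vertices values outside $E$. Then the zero set of $P=Q\oplus\Sigma$ has exactly the required singular points.

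Homogenize $P$ with a variable $z$ of weight $1/d$. Property (a) gives (H1). In the local forms from (b), the number of $\gamma$-invariant squares is odd. Keep one as $\tau^2$, and group the others into products with weights $(1-1/d,\,1/d)$. Give each product $x_ky_k$ the weights $(1-1/N,\,1/N)$. Since $v\equiv-1\pmod p$, this verifies (H2). ∎

## 6. Cyclotomic integers as sums of values of $s$

Let $\mathcal O_d\subset\mathcal O_N$ be the rings of integers of the $d$-th and $N$-th cyclotomic fields. Let $\|x\|$ be the largest modulus of a conjugate of $x$. Put $\zeta=-e^{\pi i/d}$, a primitive $d$-th root of unity. If $\eta\ne1$ is an $N$-th root of unity, then $1+\eta$ is a unit and $1-\eta$ divides $p$. Both have modulus between $1/N$ and $2$.

**Lemma 6.** *There is a list of $d^{O(1)}$ weighted homogeneous singularities $V$, with weights in $\frac1d\mathbb Z$ and $O(u\sqrt d)$ variables, with the following property. For each $x\in\mathcal O_d$, the number $2^{p+u}x$ is a sum of at most $e^{o(n)}\|x\|$ terms $\pm\sigma(V)$.*

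The list may contain the empty sum, for which $\sigma=1$.

*Proof.* Each coefficient of $x$ in the power basis of $\zeta$ has the form $\frac1d\operatorname{Tr}\big(x(\zeta^{-k}-\zeta^{-k'})\big)$. So $x$ is a sum of at most $2d\|x\|$ terms $\pm\zeta^k$.

Put $c(\eta)=(1-\eta)/(1+\eta)$ and $\zeta_l=\zeta^{p^l}$. By (F4), $c(\zeta_l)=\sigma(z^{d/p^l})$ for $l<u$. For $0\le k<p$ we have
$$\frac{2^{p-1}\zeta_l^k}{(1+\zeta_l)^{p-1}}=\big(1-c(\zeta_l)\big)^k\big(1+c(\zeta_l)\big)^{p-1-k},\tag{5}$$
$$\frac{2p\,\zeta_l^k}{1+\zeta_{l+1}}=\sum_{\epsilon^p=1}(-\epsilon)^{-k}\big(1+c(\epsilon\zeta_l)\big).\tag{6}$$

*First expansion.* Multiply (5) over $0\le l<u$, using the base-$p$ digits of an exponent $k$. For a fixed unit $\varepsilon_1$, this writes each $2^{(p-1)u}\varepsilon_1\zeta^k$ as a signed sum of $d^{O(1)}$ values of $\sigma$ on Brieskorn–Pham polynomials. Since $\|\varepsilon_1^{-1}\|=d^{O(1)}$, the assertion holds with $2^{(p-1)u}$ in place of $2^{p+u}$.

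*Second expansion.* Multiply (6) over $l\le u-2$. Expand the $p$-th roots of unity in the coefficients, together with the last digit, by (5) with $l=u-1$. For a fixed unit $\varepsilon_2$ with $\|\varepsilon_2^{-1}\|=d^{O(1)}$, this writes each $2^{p+u-2}p^{u-1}\varepsilon_2\zeta^k$ as a signed sum of $d^{O(1)}$ products. Each product is $c(\zeta_{u-1})^j$, with $j<p$, times at most one factor $c(\epsilon\zeta_l)$ for each $l\le u-2$.

We realize these factors by chain polynomials. For $\eta=\epsilon\zeta_l$, choose $w_1\in\frac1d\mathbb Z\cap(0,1)$ with $-e^{\pi iw_1}=\eta^{\pm1}$. Put $k_j=\lfloor1/w_j\rfloor$ and $w_{j+1}=1-k_jw_j$, stopping when $w_{t+1}=0$. The $k_j$ increase strictly, the integers $dw_j$ decrease strictly, and $k_j\cdot dw_j\le d$. Hence $t\le2\sqrt d$. The chain
$$C_\eta=x_1^{k_1}x_2+\dots+x_{t-1}^{k_{t-1}}x_t+x_t^{k_t}$$
has an isolated singularity and weights $w_j$. Let $C_\eta'$ be the chain with its first monomial and variable removed. Then $c(\eta)\sigma(C_\eta')=\pm\sigma(C_\eta)$.

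So multiplication by $\Pi=\prod_\eta\sigma(C_\eta')$ turns each of our products into $\pm\sigma(V)$, where $V$ has $O(u\sqrt d)$ variables. The number $\Pi$ is a product of $\ell=O(u\sqrt d)$ factors $c(\eta')^{\pm1}$ with $\eta'\neq1$. Therefore $p^\ell/\Pi\in\mathcal O_d$ and $\|p^\ell/\Pi\|=e^{o(n)}$. Thus the assertion also holds with $2^{p+u}p^{u+\ell}$ in place of $2^{p+u}$.

The greatest common divisor of the two multipliers is $2^{p+u}$. It is an integer combination of them with coefficients of size $e^{o(n)}$. ∎

Call a number *elementary* if it is a $2N$-th root of unity times a product of $O(1)$ factors $(1\pm\eta)^{\pm1}$, where each $\eta$ is an $N$-th root of unity of order at least $d/p$. Each such $1\pm\eta$ divides $(1-\zeta)^p$. An elementary number $\delta$ satisfies $\|\delta^{\pm1}\|=d^{O(1)}$.

Put $\omega=e^{\pi i/N}$. The formula for a difference of sines gives
$$\Theta=2\,\omega^{(1-N)/2}\,\frac{(1+\omega^{(p+1)/2})(1-\omega^{(p-1)/2})}{(1-\omega)(1-\omega^p)},$$
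so $\Theta/2$ is elementary. Finally, set
$$r=2^{2p+u}=O(\sqrt d).$$

**Lemma 7.** *There are an elementary number $\delta$ and a list of $d^{O(1)}$ types $U$ such that every real $y\in\frac r2\delta\,\mathcal O_N$ is a sum of at most $e^{o(n)}\|y\|$ terms $\pm s(U)$.*

*Proof.* The conjugates of $\kappa=\sigma(K)$ over $\mathbb Q(\zeta)$ are
$$\kappa_\epsilon=-1+\frac{2(1+\omega^{v+1})}{\Delta_\epsilon},\qquad \Delta_\epsilon=(1-\epsilon\omega)(1-\epsilon^{-1}\omega^v),\qquad \epsilon^p=1 .$$
We have $\Delta_\epsilon-\Delta_1=\omega(1-\epsilon)(1-\epsilon^{-1}\omega^{v-1})$ and $\prod_{\epsilon\ne1}(1-\epsilon)=p$. Hence
$$\prod_{\epsilon\ne1}(\kappa-\kappa_\epsilon)=2^{p-1}p\,\delta$$
with $\delta$ elementary.

The relative trace maps $\mathcal O_N$ into $p\,\mathcal O_d$. So for $x\in\mathcal O_N$, the polynomial
$$\Psi(T)=\frac1p\operatorname{Tr}\Big(x\prod_{\epsilon\ne1}(T-\kappa_\epsilon)\Big)$$
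lies in $\mathcal O_d[T]$. It has degree less than $p$ and coefficients of size at most $d^{O(1)}\|x\|$, and $\Psi(\kappa)=2^{p-1}\delta x$.

If $y=\frac r2\delta x$, then $y=2^{p+u}\Psi(\kappa)$. Applying Lemma 6 to the coefficients writes $y$ as a sum of at most $e^{o(n)}\|y\|$ terms $\pm\sigma(V\oplus K^{\oplus j})$. Take real parts. The terms with an odd number of variables are imaginary and disappear. The others have the form $\pm s(U)$. ∎

## 7. Proof of the theorem

**Proposition 8.** *Let $u$ be large. Let $A,A'$ be weighted homogeneous singularities in four variables with equal Milnor numbers, all of whose weights have reduced denominator $d$. Then there are polynomial singularities $G,G'$, each with multiplicity greater than $p$ and $\tilde\alpha<1/p$, such that*
$$(A^{\oplus r}\oplus G\oplus Z)^{\oplus4}\approx(A'^{\oplus r}\oplus G'\oplus Z)^{\oplus4}.$$

*Proof.* By (F4), $a=s(A)$ and $a'=s(A')$ are elementary algebraic integers congruent to $1$ modulo $2$. So
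$$S=\prod_{j=0}^{2p+u-1}\big(a^{2^j}+a'^{\,2^j}\big)$$
lies in $r\,\mathcal O_N$, and $(a-a')S=a^r-a'^r$. Define the real numbers
$$s_0=\cot(\pi/2d)^{\,n-2p+2}\,s(K)^{p-1},\qquad y=\frac{S\,s_0}{\Theta\,(aa')^r}.$$
The number $s_0$ is divisible by $(1-\zeta)^{n-2p+2}$. Since $r=o(n)$, this absorbs all the elementary factors, and $y\in\frac r2\delta\,\mathcal O_N$. Moreover,
$$\|y\|\le(2d/\pi)^n\,d^{O(r)}=(2d/\pi)^ne^{o(n)} .$$
Since $2/\pi<0.7$, Lemma 7 gives two multisets $\mathcal U^+,\mathcal U^-$ of types, of total size at most $(0.7d)^n$, such that
$$y=y^+-y^-,\qquad y^\pm=\sum_{U\in\mathcal U^\pm}s(U).$$

By Proposition 5, there are hosts $F,F'$ with one singular curve for each member of these multisets, of the following types:

| | $U\in\mathcal U^+$ | $U\in\mathcal U^-$ |
|---|---|---|
| $F$ | $U\oplus A'^{\oplus r}\oplus A'$ | $U\oplus A'^{\oplus r}\oplus A$ |
| $F'$ | $U\oplus A^{\oplus r}\oplus A$ | $U\oplus A^{\oplus r}\oplus A'$ |

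Put $G=F_N$ and $G'=F_N'$. Their monomials have weight at least $1$. The weights of the variables are less than $1/p$, and their sum tends to $(p-1)/(p^2+1)<1/p$. This gives the bound on the multiplicities and, by (F5), the bound on $\tilde\alpha$.

By (F4), $F_d$ and $F_d'$ have the Seifert form of $(x^d)^{\oplus(n-2p+2)}\oplus K^{\oplus(p-1)}$. So they are admissible by Lemma 1, and $s(F_d)=s(F'_d)=s_0$.

For a type $V\oplus K^{\oplus j}$ we have $h_V^d=1$. Its contribution to $M_e$ is therefore
$$\big(\mathbb Z[\mathbb Z/e]\otimes H(K)^{\otimes j}\big)^{\oplus\mu(V)},$$
which is stably permutation. Since $\mu(A)=\mu(A')$, the two hosts have isomorphic modules $M_e$. By Proposition 4, $G$ and $G'$ are admissible and have the same characteristic polynomial. The same holds for $A$ and $A'$, by Lemma 1.

Finally, (2) gives
$$s(G)=s_0+\Theta a'^r(a'y^++ay^-),\qquad s(G')=s_0+\Theta a^r(ay^++a'y^-).$$
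Therefore
$$a^rs(G)-a'^rs(G')=(a-a')\big(Ss_0-\Theta(aa')^ry\big)=0 .$$
Apply Proposition 3 to $A^{\oplus r}\oplus G$ and $A'^{\oplus r}\oplus G'$. ∎

*Proof of the Theorem.* By Dirichlet's theorem, choose a prime $p>2^{15}M^3$ with $p\equiv-1\pmod{M!\,M^2}$. Take $u=15k$ with $k\equiv1\pmod4$ large. Then $M!\,M^2$ divides $d+1$.

Consider the loop polynomials
$$\Lambda(a_1,a_2,a_3,a_4)=x_1^{a_1}x_2+x_2^{a_2}x_3+x_3^{a_3}x_4+x_4^{a_4}x_1,\qquad a_1a_2a_3a_4=d+1,$$
with $a_2\ge1$ and the other exponents at least $2$. They have isolated singularities. (If $a_2=1$, eliminating $x_2,x_3$ leaves a loop in two variables.) The weights satisfy $a_jw_j+w_{j+1}=1$, so $\mu=d+1$ and
$$dw_1=a_4a_3(a_2-1)+a_4-1 .$$
If $p$ divides $dw_j$, it divides $dw_{j+1}$. So all weights have reduced denominator $d$ as soon as $p\nmid dw_1$.

Put $q=p^k$. In terms of cyclotomic polynomials, $d+1=(q+1)\Phi_6(q)\Phi_{10}(q)\Phi_{30}(q)$. Define
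$$A=\Lambda\Big(2\Phi_{30}(q),\,\Phi_{10}(q),\,\Phi_6(q),\,\frac{q+1}2\Big),\qquad A_m=\Lambda\Big(\frac{d+1}{(m-1)M^2},\,m-1,\,M,\,M\Big)$$
for $2\le m\le M$. For $A$ we have $2dw_1\equiv-1\pmod p$. For $A_m$ we have $0<dw_1<M^3<p$. So Proposition 8 applies to each pair $(A,A_m)$ and gives
$$Y_m:=(A^{\oplus r}\oplus G_m\oplus Z)^{\oplus4}\ \approx\ X_m:=(A_m^{\oplus r}\oplus G_m'\oplus Z)^{\oplus4}.$$

The weights of $A$ are less than $2/q$. Hence
$$r\,\tilde\alpha(A)<2^{2p+3}(2^{15}/p)^k\longrightarrow0 .$$
Also $\tilde\alpha(Z)<2/(p-1)$. So for large $k$ we have $\tilde\alpha(Y_m)<16/p$ and $\operatorname{mult}Y_m=p$.

On the other side, $A_m$ has multiplicity $m$, so one of its weights is at least $1/m$. Thus $\operatorname{mult}X_m=m$ and $\tilde\alpha(X_m)\ge4r/m>M$.

Put
$$g=\bigoplus_{j=2}^MY_j,\qquad f_m=X_m\oplus\bigoplus_{j\ne m}Y_j .$$
Then $f_m\approx g$, so these germs are topologically equivalent by (F2). We have $\operatorname{lct}(g)<16M/p<1/M$ and $\operatorname{mult}g=p>M$. We also have $\operatorname{mult}f_m=m$ and $\tilde\alpha(f_m)>M$. To reach any larger dimension, add to all these germs the same sufficiently high powers of new variables. ∎

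*Proof of the Corollary.* The germs $f_m\oplus z^M$ have multiplicities $2,\dots,M$ and are topologically equivalent to $g\oplus z^M$. Since $\operatorname{mult}g>M$, (F7) gives $\operatorname{tr}h_g^M=\pm1$. For $g\oplus z^M$, the trace of $h^M$ is therefore $\pm(M-1)$, so its $M$-th Lefschetz number is nonzero. By (F7), every germ of this topological type has multiplicity at most $M$. None is smooth, since the Milnor number is positive. ∎

## References

[AC] N. A'Campo, *La fonction zêta d'une monodromie*, Comment. Math. Helv. 50 (1975).

[AGV] V. Arnold, S. Gusein-Zade, A. Varchenko, *Singularities of Differentiable Maps II*, Birkhäuser, 1988.

[BH] S. Balnojan, C. Hertling, *Real Seifert forms and polarizing forms of Steenbrink mixed Hodge structures*, arXiv:1712.00383.

[BS] V. Blanlœil, O. Saeki, *Cobordism of algebraic knots defined by Brieskorn polynomials*, arXiv:0903.4253.

[Bu] N. Budur, *Singularity invariants related to Milnor fibers: survey*, arXiv:1012.3150.

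[CR] C. Curtis, I. Reiner, *Methods of Representation Theory II*, Wiley, 1987.

[Du] A. Durfee, *Fibered knots and algebraic singularities*, Topology 13 (1974).

[FP] J. Fernández de Bobadilla, T. Pełka, *Symplectic monodromy at radius zero and equimultiplicity of μ-constant families*, Ann. of Math. 200 (2024).

[Ka] M. Kato, *A classification of simple spinnable structures on a 1-connected Alexander manifold*, J. Math. Soc. Japan 26 (1974).

[Ko] J. Kollár, *Singularities of pairs*, Proc. Sympos. Pure Math. 62 (1997).

[Ma] D. Massey, *The Sebastiani–Thom isomorphism in the derived category*, Compositio Math. 125 (2001).

[Mc] M. McLean, *Floer cohomology, multiplicity and the log canonical threshold*, Geom. Topol. 23 (2019).

[Ne] A. Némethi, *The real Seifert form and the spectral pairs of isolated hypersurface singularities*, Compositio Math. 98 (1995).

[PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

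[S1] M. Saito, *On the exponents and the geometric genus of an isolated hypersurface singularity*, Proc. Sympos. Pure Math. 40 (1983).

[S2] M. Saito, *On Steenbrink's conjecture*, Math. Ann. 289 (1991).

[Sa] J. E. Sampaio, *The metric Zariski multiplicity conjecture in dimension 4*, arXiv:2610.41954.

[Si] D. Siersma, *The monodromy of a series of hypersurface singularities*, Comment. Math. Helv. 65 (1990).

[St] J. Steenbrink, *Mixed Hodge structure on the vanishing cohomology*, in Real and Complex Singularities (Oslo, 1976).

[To] J.-C. Tougeron, *Idéaux de fonctions différentiables I*, Ann. Inst. Fourier 18 (1968).

[Va] A. Varchenko, *The complex exponent of a singularity does not change along strata μ = const*, Funct. Anal. Appl. 16 (1982).
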